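# On asymptotic stability of planar kinks for the $\phi^4$ model in every dimension $n\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $\phi^4$ kink is a planar solution of a Nonlinear Wave Equation (NLW) on $\mathbb R^n$. We prove that it is asymptotically stable under small compactly supported perturbations for every $n\ge 2$, with optimal powers of decay in time. The case $n=3$ is due to Cuccagna, who left $n=2$ open. For $n=2$ the limit is a translate of the kink, the front is asymptotic to a free 1D wave, and inside the light cone the remainder decays at the exact rate $(t\log t)^{-1/2}$.

## §1 Introduction

Let $n=1+d\ge2$ and $(x,y)\in\mathbb R\times\mathbb R^d$. The NLW
$$u_{tt}-\Delta u-2u+2u^3=0\tag{1.1}$$
has the stationary kink $H(x)=\tanh x$. A dilation by $\sqrt2$ turns (1.1) into the equation of [C]. We study solutions $u=H+w$ with real data $w(0)=w_0$, $w_t(0)=w_1$. Put
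$$\varrho=\sqrt{(1+t)(1+|t-|y||)},\qquad \varphi(x)=\sqrt{3/2}\,\tanh x\,\operatorname{sech}x .$$

**Theorem 1.1.** *Let $n\ge2$, $K>0$ and $s=\max(10,n+4)$. There are $\epsilon_0,C>0$ with the following property. Let $w_0,w_1$ be smooth and supported in $|(x,y)|\le K$, with $\epsilon=\|(w_0,w_1)\|_{H^s\times H^{s-1}}\le\epsilon_0$. Then $u$ exists and is smooth for all $t\ge0$, and*
$$u=H(x-\sigma(t,y))+v(t,x,y),\qquad \int v\,H'(x-\sigma)\,dx=0,\tag{1.2}$$
$$\|v(t,\cdot,y)\|_{H^1(\mathbb R)}\le C\epsilon\,(1+t)^{-\frac{n-1}2},\qquad |\sigma(t,y)|\le C\epsilon\,\varrho^{-(n-2)}.\tag{1.3}$$

**Theorem 1.2.** *Let $n=2$ in Theorem 1.1.*

(a) *We have $|v|\le C\epsilon\,\varrho^{-1/2}(1+\epsilon^2\log\varrho)^{-1/2}$.*

(b) *There are $\kappa>0$, a number $\sigma_\infty=-\frac38\iint w_1H'\,dx\,dy+O(\epsilon^2)$, and continuous functions $h_\pm$, vanishing on $]-\infty,-K]$ and tending to $\sigma_\infty$ at $+\infty$, such that*
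$$|\sigma(t,y)-h_+(t-y)-h_-(t+y)+\sigma_\infty|\le C\epsilon(1+t)^{-\kappa}.$$
*In particular $u\to H(x-\sigma_\infty)$ uniformly on $|y|\le\theta t$, for every $\theta<1$.*

(c) *Fix data with $\iint w_j\varphi\,dx\,dy\ne0$ for at least one $j$. For all their sufficiently small nonzero multiples, $a=\int v\,\varphi(x-\sigma)dx$ satisfies*
$$\lim_{t\to\infty}t\log t\,(a_t^2+3a^2)(t,0)=\frac2\Gamma,\qquad\Gamma=\frac{9\pi^2}{\sqrt6\,\sinh^2(\pi\sqrt2)},$$
*and $\limsup_{t\to\infty}\,(t\log t)^{1/2}\|v(t,\cdot,0)\|_{L^\infty}>0$.*

For $n=3$, (1.3) gives $|w|\le C\epsilon\varrho^{-1}$. This is the conclusion of Theorem 1.1 in [C], where $s=24$. Theorem 3.2 of [C] bounds $\sigma$ only by $\varrho^{-1/2+\delta}$. It also gives a faster rate for the radiation alone, which we do not pursue. The powers of $t$ in (1.3) are optimal, see §12.

The case $n=2$ is posed in [C] and, to our knowledge, has remained open. It differs from the others because $H(x-f(t-y))$ solves (1.1) for every $f$ [VV], and by (b) the perturbation $w$ does not in general tend to $0$.

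We do not treat $n=1$. There the linear solution $\varphi(x)\cos(\sqrt3t)$ rules out any bound $|v|\le\epsilon h(t)$ with a fixed $h\to0$. For $n=1$ see [HPW] for orbital stability, [KMM] for local asymptotic stability under odd perturbations, [DM] for long time estimates, and [CDKP, CLY] for related models. The logarithm in Theorem 1.2 comes from radiation damping [SW], and $\Gamma\approx0.020$ is the damping rate found formally for $n=1$ in [MM].

From [C] we take the idea of using the hyperbolic coordinates $(T,Y)$ of [K, DFX] in the variables $(t,y)$ only. The quadratic terms then have coefficient $T^{-d/2}$. For $d=1$ a direct energy estimate allows growth like $\exp(C\epsilon\sqrt T)$, so every quadratic interaction must be examined. Three points are specific to our proof.

1. The radiation is parametrized by an explicit wave operator centred at $\sigma$. It comes from the Darboux factorization, used for kinks in [KM, LS]. The resulting system is semilinear, with flat linear part.
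2. For $d=1$ there are three kinds of resonances. One is removed by parity and one cancels in a suitably weighted energy. The third includes the parametric instability found in [BJQU]. Each transversal frequency crosses it only once, and we absorb it with a time dependent weight, in the spirit of [A, BM].
3. The function $\sigma$ is controlled by conservation of $x$-momentum. A correction of this kind is used in 1D in [CLY].

In §§2–5 we set up a continuity argument. In §§6–8 we bound the radiation and $\sigma$. The energy inequalities are in §§9–10, and §10 is needed only for $n=2$. The theorems are proved in §§11–12.

## §2 Spectral decomposition and longitudinal smoothing

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_x$ for the product and norm of $L^2(\mathbb R_x)$, of $\mathbb C$, or of their direct sums. Let $\xi=-i\partial_x$, $B=\sqrt{4+\xi^2}$ and $M=\|H'\|_x^2=4/3$. The linearized operator $L=-\partial_x^2+6H^2-2$ satisfies $LH'=0$ and $L\varphi=3\varphi$. With $D_j=\partial_x+jH$ set
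$$W=D_2^*D_1^*(1-\partial_x)^{-1}(2-\partial_x)^{-1}=1+3\big[(1-H)\partial_x-H'\big](1-\partial_x)^{-1}(2-\partial_x)^{-1}.\tag{2.1}$$

**Lemma 2.1.** *$W$ is an isometry of $L^2$ onto $\{H',\varphi\}^\perp$. Moreover $LW=WB^2$ and $W1=(3H^2-1)/2$.*

PROOF. We have $L=D_2^*D_2$, $D_2D_2^*=D_1^*D_1+3$ and $D_1D_1^*=1-\partial_x^2$. These give $LW=WB^2$ and $W^*W=1$. The kernel of $W^*$ is that of $D_1D_2$, which is spanned by $H'$ and $\varphi$. The last formula follows from (2.1). ∎

For $T\ge1$ and $k\in\mathbb R$ put
$$\eta=k/T,\qquad\mu=\sqrt{4+\eta^2},\qquad\nu=\sqrt{4+\eta^2+\xi^2},\qquad[f]_\nu=\|\langle x\rangle^{-2}\xi\nu^{-1}f\|_x .$$
For $k=0$ we write $[f]_B$. A symbol $c(\xi,T,k)$ is *admissible* if $|\partial_\xi^i(T\partial_T)^lc|\le C_i\langle\xi\rangle^{-i}$ for all $i$ and $l\le1$. Examples are $\xi/\nu$ and $B/\nu$. The letter $c$ always denotes an admissible multiplier. It is bounded on each $\langle x\rangle^rL^2$, and $cB^{-1}$ is bounded on $L^1$. An interval $I=[T_1,T_2]$ is *dyadic* if $T_2\le2T_1$. A dot denotes $\partial_T$.

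We use the classical estimate
$$\|e^{itB}B^{-2}f\|_{L^\infty_x}\lesssim\langle t\rangle^{-1/2}\|f\|_{L^1_x}.\tag{2.2}$$

**Lemma 2.2.** *Let $\dot h=(i\nu+\gamma(T))h+F+F'$ on a dyadic $I$, with $\gamma$ real and $\gamma\le C/T$. Then, uniformly in $k$,*
$$\big\|[h]_\nu\big\|_{L^2(I)}\lesssim\|h(T_1)\|_x+\|\langle x\rangle^2F\|_{L^2(I;L^2_x)}+\|F'\|_{L^1(I;L^2_x)}.\tag{2.3}$$
*For $k=0$ and $\gamma=0$ this holds on every interval, and*
$$[e^{itB}f]_B\lesssim\langle t\rangle^{-3/2}\|\langle x\rangle^2f\|_x.\tag{2.4}$$

PROOF. In Duhamel's formula $\gamma$ contributes a bounded scalar factor, which does not affect the bounds below. Let $t=|T-T'|$ and $\Theta=\int_{T'}^T\nu\,d\tau$. Take integer translates $\chi_j$ of a smooth function, with $\sum\chi_j^2=1$ and $\operatorname{supp}\chi_j\subset\{|\xi-j|\le3/4\}$. Put $b_j=\langle j\rangle/\nu|_{\xi=j,T=T_1}$. We claim
$$\Big|\int e^{i\Theta}\frac\xi\nu\chi_j^2\hat f\,\bar{\hat g}\,d\xi\Big|\lesssim b_j\langle b_jt\rangle^{-3/2}\|\chi_j\hat f\|_{H^2}\|\chi_j\hat g\|_{H^2}.$$
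This is trivial if $b_jt\le1$. For $j\ne0$ we have $|\Theta'|\approx b_jt$ and $|\Theta''|+|\Theta'''|\lesssim b_jt$, and we integrate by parts twice. For $j=0$, $\xi/\nu$ equals $\Theta'/t$ times a function with bounded derivatives. We integrate by parts once and apply van der Corput's lemma, with $|\Theta''|\approx b_0t$.

Now $\sum_j\|\chi_j\hat f\|_{H^2}^2\lesssim\|\langle x\rangle^2f\|_x^2$. So Young's inequality in time and Cauchy–Schwarz in $j$ bound the contribution of $F$. The same bound and $TT^*$ treat $h(T_1)$, and Minkowski's inequality then treats $F'$. For $k=0$ we have $b_j\approx1$ at all times, which gives the last assertions. ∎

**Lemma 2.3.** *Let $b$ be a bounded bilinear form on $\langle x\rangle^4L^2$ with $b(1,1)=0$. Then $|b(f,g)|\lesssim[f]_B\|g\|_x+\|f\|_x[g]_B$.*

PROOF. Write $f=f_1+(\xi B^{-1})^2f$ with $f_1=4B^{-2}f$. Since $\|\langle x\rangle^{-2}f_1'\|_x\lesssim[f]_B$, we get $\|\langle x\rangle^{-4}(f-f_1(0))\|_x\lesssim[f]_B$. Also $|f_1(0)|\lesssim\|f\|_x$. Treat $g$ likewise and expand. ∎

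## §3 Modulation

Let $f_\sigma=f(\cdot-\sigma)$, and let $W_\sigma$ be (2.1) with $H_\sigma$ in place of $H$. For $q=(a,g)\in\mathbb R\oplus L^2_x$ put
$$Eq=a\varphi_\sigma+W_\sigma g,\qquad Bq=(\sqrt3a,Bg).$$
Then $E$ is an isometry onto $(H'_\sigma)^\perp$ which conjugates $B^2$ to the translate of $L$. Primes on $E$ and $W$ denote $\partial_\sigma$. The operator $\mathcal K=E^*E'$ is antisymmetric. By (2.1), $W_\sigma$ is a finite sum of operators $p(H_\sigma)c(\xi)$ with $p$ polynomial, and $W'$ is a finite sum of operators $\theta_\sigma c(\xi)B^{-1}$ with $\theta$ Schwartz.

While $w(t,\cdot,y)$ is small in $H^1_x$, the Implicit Function Theorem gives a unique small $\sigma$ satisfying (1.2). It depends smoothly on $w(t,\cdot,y)$ and vanishes with it. Write $v=Eq$, $\square=\partial_t^2-\Delta_y$ and $Q(f,g)=f_tg_t-\nabla_yf\cdot\nabla_yg$. We substitute in (1.1) and project:
$$(M-\langle v,H''_\sigma\rangle)\square\sigma=\langle\mathcal N,H'_\sigma\rangle,\qquad(\square+B^2)q=-E^*\mathcal N-(\square\sigma)\mathcal Kq,\tag{3.1}$$
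$$\mathcal N=6H_\sigma v^2+2v^3+2E'Q(\sigma,q)+Q(\sigma,\sigma)(H''_\sigma+E''q).$$

Let $\partial$ be the differential in $(t,y)$. Multiplying (1.1) by $u_x$ and integrating in $x$ shows that $\langle\partial u,u_x\rangle$ has zero Minkowski divergence. Now $\partial u=-(H'_\sigma-E'q)\partial\sigma+E\partial q$ and $u_x=H_\sigma'-E'q+W_\sigma g_x$. Hence $M\partial\sigma-J$ is divergence free, where
$$J=\langle\partial g,g_x\rangle-\langle\partial q,\mathcal Kq\rangle+\big(M-\langle H'_\sigma-E'q,H'_\sigma+v_x\rangle\big)\partial\sigma.\tag{3.2}$$

## §4 Short times, hyperbolic coordinates and vector fields

We translate time so that the data are given at $t=T_0=K+1$. Then $w$ is supported in $|(x,y)|\le t-1$. Write $(t,y)=TY$ with $Y$ in the unit hyperboloid $\mathbb H^d$, and let $R$ be the distance from $Y$ to the vertex. The functions $\sigma,q$ are supported in $|y|\le t-1$, and there
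$$e^R\le T,\qquad t\le Te^R\le T^2,\qquad T\approx\varrho.\tag{4.1}$$
On the support of $w$ we also have $|x|\le T$.

From now on $\nabla$, $\operatorname{div}$ and $\Delta$ refer to $\mathbb H^d$. Thus $\partial=(\partial_T,T^{-1}\nabla)$ and $\square=\partial_T^2+\frac dT\partial_T-T^{-2}\Delta$. We write $\|\cdot\|$ and $(\cdot|\cdot)$ for the $L^2$ norm and product in $(x,Y)$, and $\|\cdot\|_\infty=\sup_Y\|\cdot\|_x$.

Set $N=s-2=\max(8,d+3)$ and $\ell=N-2$. The part of the support with $T\le T_0$ is compact. By the local theory [Ho], for small $\epsilon$ the solution is smooth there. By the trace theorem, its derivatives of order $\le N+1$ are $O(\epsilon)$ in $L^2(\{T=T_0\})$, and they differ by $O(\epsilon^2)$ from those of the linearized solution.

Let $Z$ range over Klainerman's fields $t\partial_{y_i}+y_i\partial_t$ and $y_i\partial_{y_j}-y_j\partial_{y_i}$. These are the Killing fields of $\mathbb H^d$. They act on tensors as Lie derivatives and commute with $\partial$ and $\operatorname{div}$. For $d=1$ we identify $\mathbb H^1$ with $\mathbb R$, and $Z=\partial_Y$. We use the standard inequalities $-\Delta\ge(d-1)^2/4$,
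$$|\nabla^jf|\lesssim\sum_{|I|\le j}|Z^If|,\qquad e^{\frac{d-1}2R}\|f(Y)\|_x\lesssim\sum_{|I|\le[d/2]+1}\|Z^If\|,\tag{4.2}$$
$$\Big\|\prod_l\|Z^{I_l}f_l\|_x\Big\|\lesssim\sum_l\sum_{|I|\le j}\|Z^If_l\|\prod_{l'\ne l}\|f_{l'}\|_\infty\quad\text{if }\sum_l|I_l|\le j.\tag{4.3}$$
The inequalities (4.2) are read off in polar coordinates. Moser's inequality (4.3) holds because the $Z$ are divergence free.

Fix a uniform partition of unity $\{\chi_i\}$ on $\mathbb H^d$ with small supports, and let $\|f\|_{\mathcal A^\ell}=\sum_i\|\chi_if\|_{H^\ell}$. By Cauchy–Schwarz, $H^\ell\cdot H^\ell\subset\mathcal A^\ell$.

**Lemma 4.1.** *Let $\square\phi=0$, with compactly supported data on $T=\tau$. For $T\ge\tau$,*
$$T^{\frac{d+1}2}\|\partial\phi(T)\|\lesssim(1+\log(T/\tau))\,\tau^{\frac{d+1}2}\|\partial\phi(\tau)\|,\tag{4.4}$$
$$T^{d-1}\|\phi(T)\|_\infty\lesssim\tau^{d-1}\big(\|\phi(\tau)\|_{\mathcal A^\ell}+\|\tau\dot\phi(\tau)\|_{\mathcal A^{\ell-1}}\big).\tag{4.5}$$
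*If $d=1$, the right side of (4.5) bounds $\|\phi\|_{W^{5,\infty}}+\|T\dot\phi\|_{W^{4,\infty}}+\|T\partial\phi\|_{L^1}$ at every $T>0$.*

PROOF. The function $\psi=T^{(d-1)/2}\phi$ solves $(T\partial_T)^2\psi=(\Delta+(d-1)^2/4)\psi$. For $d=1$ everything follows from d'Alembert's formula. For $d\ge2$ the conserved energy is nonnegative and controls $\|T\dot\psi\|$. So $\|\psi\|$, and then $\|\nabla\psi\|$, grow at most like $\log(T/\tau)$. This gives (4.4).

For (4.5), the partition of unity, scaling and Lorentz invariance reduce us to $\tau=1$ and data near the vertex. At $t=2$ the solution then has Cauchy data in $H^\ell\times H^{\ell-1}$ supported in $|y|\le3/2$. As $\ell\ge d+1$, the classical decay estimate [Ho, §6.2] gives $|\phi|\lesssim(t(t-|y|))^{-(d-1)/2}\approx T^{1-d}$. ∎

## §5 Energies and the continuity argument

Put
$$V=(A,G)=T^{d/2}q,\qquad S=(S_0,S_1)=T^{d/2}\partial\sigma,\qquad U=(S,\partial V,BV).$$
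Then (3.1) becomes
$$T^{d/2}\square\sigma=F_0,\qquad\ddot V+B^2V-T^{-2}\big(\Delta+\tfrac{d(d-2)}4\big)V=(F_1,F_2),\tag{5.1}$$
$$F=T^{-d/2}\big(M^{-1}\langle\mathcal N_2,H'_\sigma\rangle,\,-E^*\mathcal N_2\big)+\mathcal R,\qquad\mathcal N_2=6H_\sigma(EV)^2+2S_0E'\dot V.\tag{5.2}$$
Here $\mathcal R$ is a sum of terms of the types
$$T^{-d/2}S\,S,\qquad T^{-d/2}S_1\,T^{-1}\nabla V,\qquad T^{-1-d/2}S_0V,\qquad T^{-d}\,U\,U\,U.\tag{5.3}$$
Their coefficients are bounded multilinear maps, smooth in $(\sigma,T^{-d/2}BV,T^{-1})$. Every term of $\mathcal R_2$ other than $-2T^{-d}W_\sigma^*(W_\sigma G)^3$ contains a factor which is Schwartz in $x$.

For $0\le j\le N$ let $\delta_j=\max(1,j^2)\delta$ and
$$\mathcal E_j=\sum_{|I|\le j}\|Z^IU\|+T^{1/2}\sum_{|I|\le j-1}\|Z^IS\|.$$
We assume on $[T_0,T^*[$, for a small $\epsilon_1\ge\epsilon$,
$$\mathcal E_j\le\epsilon_1T^{\delta_j},\qquad\|\dot V\|_\infty+\|BV\|_\infty+\|\sigma\|_\infty\le\epsilon_1.\tag{5.4}$$
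If $d=1$ we also assume, with $\tilde{\mathcal E}_j$ defined in (10.3),
$$\tilde{\mathcal E}_j\le\epsilon_1T^{\delta_j},\qquad\|\sigma\|_{W^{5,\infty}}+\|T\dot\sigma\|_{W^{4,\infty}}\le\epsilon_1.\tag{5.5}$$

**Proposition 5.1.** *For $\delta$ small and fixed, and $\epsilon_1$ small, (5.4)–(5.5) imply the same inequalities with $\epsilon_1$ replaced by $C\epsilon_2$, where $\epsilon_2=\epsilon+\epsilon_1^{3/2}$.*

The proof occupies §§6–11. Constants never depend on $\epsilon$, $\epsilon_1$ or $T^*$. The letter $\kappa$ denotes small positive exponents independent of $\delta$, and $\delta$ is chosen much smaller than all of them. The assumptions imply
$$\|U\|_\infty+T\|\partial\sigma\|_\infty\lesssim\epsilon_1,\qquad\|Z^I\sigma\|\lesssim\epsilon_1T^{\delta_j}\quad(|I|\le j).\tag{5.6}$$
For $d\ge2$ this follows from (4.2) and the spectral gap. For $d=1$ it follows from (5.5), the second sum in $\mathcal E_j$, and $|Y|\le\log T$.

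## §6 A normal form

We need a version of Shatah's normal form [Sh]. In this section either $d=1$ and $k$ is dual to $Y$, or $d$ is arbitrary and $\nu=B$. Let $p$ be a polynomial in $H$ and let $\iota,\iota'=\pm1$. Put $r_f=\dot f-i\iota Bf$ and $r_h=\dot h-i\iota'\nu h$.

**Lemma 6.1.** *There are bilinear operators $\mathcal B$ and*
$$\Pi(f,h)=\int_{\mathbb R}(c_\lambda B^{-1}f)(c'_\lambda\nu^{-1}h)\,d\lambda,\tag{6.1}$$
*where $c_\lambda=c_\lambda(\xi)$ and the products of seminorms of $c_\lambda$ and $c'_\lambda$ decrease rapidly in $\lambda$, such that*
$$(\partial_T-i\nu)\mathcal B(f,h)=p\,(B^{-1}f)(\nu^{-1}h)-2p_x\Pi_x-p_{xx}\Pi+\mathcal B(r_f,h)+\mathcal B(f,r_h)+\mathrm{Err},\tag{6.2}$$
$$\|\mathcal B(f,h)\|\lesssim(\|f\|_\infty+T^{-1}\|\nabla f\|_\infty)\|h\|,\qquad\|\mathrm{Err}\|\lesssim T^{-1}\sum_{i\le2}\|\nabla^if\|_\infty\|h\|.\tag{6.3}$$
*If $\nu=B$, then $\mathrm{Err}=0$ and for each $Y$*
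$$\|\mathcal B\|_x+\|B^{-2}\mathcal B\|_{L^1_x}\lesssim\|f\|_x\|h\|_x,\qquad\|\langle x\rangle^2\mathcal B\|_x\lesssim\|\langle x\rangle^2f\|_x\|h\|_x,\tag{6.4}$$
*where the weight may also be put on $h$.*

PROOF. Write the $x$-frequencies of $f,h$ as $\xi_1=2\sinh\vartheta_1$ and $\xi_2=\mu\sinh\vartheta_2$. Let $\Omega=\iota B(\xi_1)+\iota'\nu(\xi_2)$. Then
$$\nu(\xi_1+\xi_2)^2-\Omega^2=-4\big(1+\iota\iota'\mu\cosh(\vartheta_1-\iota\iota'\vartheta_2)\big).$$
Since $\mu\ge2$, the reciprocal $b$ and $\mu\partial_\mu b$ are Schwartz functions of $\vartheta_1-\iota\iota'\vartheta_2$, uniformly in $\mu$. Let $\Pi$ and $\tilde\Pi$ be the operators with symbols $b$ and $i\Omega b$, applied to $(B^{-1}f,\nu^{-1}h)$, with $\eta$ acting on $h$. The symbols $e^{i\lambda\vartheta_j}$ are admissible, with seminorms of polynomial growth in $\lambda$. So Fourier inversion gives (6.1). It gives a similar formula for $\tilde\Pi$, with either $B^{-1}$ or $\nu^{-1}$ omitted.

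Set $\mathcal B=p\tilde\Pi+i\nu(p\Pi)$. Differentiation yields (6.2). The term Err collects the time derivatives of the symbols, and the terms of $-T^{-2}\partial_Y^2\Pi$ in which a derivative falls on $f$. The estimates follow from (6.1), Hölder's inequality and $H^1_x\subset L^\infty_x$. ∎

## §7 Bounds on the radiation

In §§7–8 we treat $T^{-2}\Delta V$ as a source term, and multipliers depend only on $\xi$. For a Banach space $\mathcal X$, the notation $f=O_{\mathcal X}(T^r)$ means
$$\|f\|_{H^\ell(\mathbb H^d;\mathcal X)}\lesssim\epsilon_1T^{r+C\delta}.$$
We omit $\mathcal X$ if it is $L^2_x$ or $\mathbb C$. These bounds can be multiplied, because $\ell\ge d+1$. We use the norms
$$\|f\|_{\mathcal W}=\|\langle x\rangle^2f\|_x,\qquad\|f\|_{\mathcal Y}=\|f\|_x+\|B^{-2}f\|_{L^1_x}.$$

Put $\alpha=\dot A+i\sqrt3A$ and $\zeta=\dot G+iBG$, and write $f^+=f$, $f^-=\bar f$. By (5.4), each of $\sigma,\alpha,\zeta,\nabla V,\Delta V,T^{1/2}S$ is $O(1)$. For $|x|>T$ the function $v=H-H_\sigma$ is exponentially small. Hence $\zeta$ and $\Delta G$ are $O_{\mathcal W}(T^2)$, and by interpolation they are $O_{\mathcal Y}(T^{1/2})$.

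The part of $\dot\zeta-iB\zeta$ with no Schwartz factor is
$$r=T^{-d/2}\mathcal Q-2T^{-d}W_\sigma^*(W_\sigma G)^3+T^{-2}\big(\Delta+\tfrac{d(d-2)}4\big)G,\qquad\mathcal Q=-6W^*\big(H(WG)^2\big).$$
We may take $\sigma=0$ in $\mathcal Q$ because $H_\sigma-H$ is Schwartz. The remaining part is $O_{\mathcal W}(T^{-1/2})$. Now $\mathcal Q$ is a finite sum of terms $c_0[p\,(B^{-1}c_1\zeta^\pm)(B^{-1}c_2\zeta^\pm)]$. Using Lemma 6.1 with $\nu=B$, put
$$\tilde\zeta=\zeta-T^{-d/2}\sum c_0\mathcal B(c_1\zeta^\pm,c_2\zeta^\pm)=\zeta+O(T^{-1/2}).\tag{7.1}$$
With the real Schwartz function $\beta=-6W^*(H\varphi^2)$ we obtain
$$(\partial_T-iB)\tilde\zeta=T^{-d/2}A^2\beta_\sigma+F^{\rm loc}+F^{\rm far}.\tag{7.2}$$

Up to $O_{\mathcal W}(T^{-1})$, the term $F^{\rm loc}$ is an absolutely convergent superposition of terms $T^{-d/2}c_0[\theta\,(c_1B^{-1}\zeta^\pm)f]$. Here $\theta$ is Schwartz in $x$ and smooth in $\sigma$, and $f$ is $A$ or $c_2\zeta^\pm$.

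The term $F^{\rm far}$ consists of the last two terms of $r$ and of terms $T^{-1-d/2}\mathcal B(\zeta,\zeta)$, $T^{-d/2}\mathcal B(r,\zeta)$ and $T^{-d/2}\mathcal B(\zeta,r)$. By (6.4),
$$F^{\rm loc}=O_{\mathcal W}(T^{-1/2}),\qquad F^{\rm far}=O_{\mathcal Y}(T^{-1}),\qquad F^{\rm far}=O_{\mathcal W}(T).\tag{7.3}$$

**Lemma 7.1.** *For every admissible $c(\xi)$ we have $cB^{-1}\zeta=O_{L^\infty_x}(T^{-\kappa})$. Moreover*
$$F^{\rm loc}=O_{\mathcal W}(T^{-\frac12-\kappa}),\qquad F^{\rm far}=O_{\mathcal Y}(T^{-1-\kappa}),\qquad\square\sigma=O(T^{-1-\kappa}).\tag{7.4}$$

PROOF. By (7.1) we may estimate $\tilde\zeta$. For small $\lambda$ let $\chi(\xi)$ be a smooth cutoff at scale $\lambda$ which removes $|\xi|>1/\lambda$ and the $\lambda$-neighbourhoods of $0,\pm\sqrt8$. By Cauchy–Schwarz in $\xi$, $(1-\chi)cB^{-1}\tilde\zeta=\lambda^{1/2}O_{L^\infty_x}(1)$.

Apply Duhamel's formula to (7.2). Use (2.4) for the data and the first two sources, and (2.2) for the third. By (7.3),
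$$\langle x\rangle^{-2}\chi cB^{-1}\tilde\zeta=\lambda^{-C}O_{L^\infty_x}(T^{-1/2}).$$
Take for $\lambda$ a small negative power of $T$. Then $\langle x\rangle^{-2}cB^{-1}\zeta=O_{L^\infty_x}(T^{-\kappa})$, and this gives the first bound in (7.4).

Now drop the weight and use (2.2) for all terms. The data and $F^{\rm far}$ contribute $\lambda^{-C}O_{L^\infty_x}(T^{-1/2})$, and $F^{\rm loc}$ contributes $\lambda^{-C}O_{L^\infty_x}(T^{-\kappa})$. For the remaining source we have
$$A^2=\tfrac1{12}(2|\alpha|^2-\alpha^2-\bar\alpha^2),\qquad\dot\alpha-i\sqrt3\alpha=O(T^{-1/2}),\qquad\dot\sigma=O(T^{-1}).\tag{7.5}$$
On the support of $\chi$, the distance from $B$ to $\{0,\pm2\sqrt3\}$ is $\gtrsim\lambda$. One integration by parts in time bounds this contribution by $\lambda^{-C}O_{L^\infty_x}(T^{-1/2})$. A new choice of $\lambda$ proves the first assertion.

It follows that $\mathcal Q=O(T^{-\kappa})$ and that the cubic term in $r$ is $O_{\mathcal Y}(T^{-1-\kappa})$. This gives the bound on $F^{\rm far}$. The bound on $\square\sigma$ follows from (5.2), because $\langle HH',\varphi^2\rangle=0$. ∎

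We split
$$\tilde\zeta=\zeta_1+\zeta_2,\qquad\zeta_1=\int_{T_0}^Te^{i(T-\tau)B}\tau^{-d/2}A^2(\tau)\beta_{\sigma(\tau)}\,d\tau.\tag{7.6}$$

**Lemma 7.2.** *We have $\langle x\rangle^{-2}\xi B^{-1}\zeta_1=O(T^{-1/2})$, and*
$$\int_{T_0}^{T^*}\|\langle x\rangle^{-2}\xi B^{-1}\zeta_2\|^2_{H^\ell(\mathbb H^d;L^2_x)}dT\lesssim\epsilon_1^2,\qquad\langle x\rangle^{-2}\xi B^{-6}\zeta_2=O(T^{-\frac12-\kappa}).\tag{7.7}$$

PROOF. The bound on $\zeta_1$ follows from (2.4). The integral is bounded by (2.3) and (7.4). In the last bound, (2.4) handles the data and $F^{\rm loc}$. For $\tau\le T^{1/4}$, the source $F^{\rm far}$ contributes $O(T^{-1})$, by (2.4) and (7.3). For $\tau\ge T^{1/4}$ it contributes $O(T^{-1/2-\kappa/4})$, by (2.2) and (7.4). ∎

## §8 Estimates for $\sigma$

Let $J=(J_0,J_1)$ be the components of (3.2) corresponding to $\partial=(\partial_T,T^{-1}\nabla)$. For any function $P$, the conservation law of §3 can be written
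$$\dot\sigma=\pi+f_0,\qquad\dot\pi+\tfrac dT\pi-T^{-2}\Delta\sigma=f_1,\tag{8.1}$$
$$Mf_0=J_0-T^{-d}P,\qquad Mf_1=T^{-d}\dot P-T^{-1}\operatorname{div}J_1.$$

**Lemma 8.1.** *For $P=\frac12\langle\xi B^{-1}\tilde\zeta,\tilde\zeta\rangle$ we have*
$$T^d\|f_0\|_{\mathcal A^\ell}+\int_T^{T^*}\tau^d\|f_1\|_{\mathcal A^{\ell-1}}d\tau\lesssim\epsilon_1^2T^{-\kappa}.\tag{8.2}$$
*Hence $\|\sigma\|_\infty\lesssim\epsilon_2T^{1-d}$, and for $d=1$ also $\|\sigma\|_{W^{5,\infty}}+\|T\dot\sigma\|_{W^{4,\infty}}\lesssim\epsilon_2$.*

PROOF. All terms are at least quadratic, so $H^\ell$ bounds on their factors give $\mathcal A^\ell$ bounds. By (3.2), up to products of size $T^{-1/2+C\delta}$,
$$T^dJ_1=0,\qquad T^dJ_0=\langle\dot G,G_x\rangle-\langle\dot V,\mathcal KV\rangle.$$
Here $\langle\dot G,G_x\rangle=\frac12\langle\xi B^{-1}\zeta,\zeta\rangle$, which differs from $P$ by another such product. Also
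$$\langle\dot V,\mathcal KV\rangle=\langle E\dot V,W'G\rangle-A\langle W_\sigma\dot G,\varphi'_\sigma\rangle,$$
and this gains $T^{-\kappa}$ by Lemma 7.1. It remains to estimate
$$\dot P=\operatorname{Re}\langle\xi B^{-1}\tilde\zeta,\;T^{-d/2}A^2\beta_\sigma+F^{\rm loc}+F^{\rm far}\rangle.$$
The term with $F^{\rm far}$ is covered by (7.4). For $F^{\rm loc}$ use (7.4), Lemma 7.2 and Cauchy–Schwarz on dyadic intervals. The pairing of $\zeta_2$ with $\beta_\sigma$ is covered by (7.7).

For the pairing with $\zeta_1$, note that $\langle\xi B^{-1}e^{itB}\beta_\sigma,\beta_\sigma\rangle=0$, because $|\hat\beta|^2$ is even. So in (7.6) we may replace $\beta_{\sigma(\tau)}$ by $\beta_{\sigma(\tau)}-\beta_{\sigma(T)}=\log(T/\tau)\,O_{\mathcal W}(1)$. By (2.4) this term is at most
$$C\epsilon_1^2T^{-\frac12+C\delta}\int_{T_0}^T\langle T-\tau\rangle^{-3/2}\tau^{-1/2}\log(T/\tau)\,d\tau\lesssim\epsilon_1^2T^{-\frac32+C\delta}.$$
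This proves (8.2). The bounds on $\sigma$ follow from Lemma 4.1 and Duhamel's formula for (8.1). ∎

## §9 Energy inequalities without oscillations

By (4.3), (5.4) and (5.6), for $|I|\le j$,
$$\|Z^IF\|\lesssim\epsilon_1^2T^{-\frac d2+\delta_j},\qquad\|Z^IJ\|\lesssim\epsilon_1^2T^{-d+\delta_j}.\tag{9.1}$$

**Lemma 9.1.** *For all $d$, the second sum in $\mathcal E_j$ is $\lesssim\epsilon_2T^{\delta_j}$. If $d\ge2$, then $\mathcal E_j\lesssim\epsilon_2T^{\delta_j}$.*

PROOF. Apply $Z^I$, $|I|\le j-1$, to (8.1) with $P=0$. By (4.4) and (9.1),
$$T^{1/2}\|Z^IS\|\lesssim\epsilon(1+\log T)+\epsilon_1^2T^{\delta_j}+\epsilon_1^2\int_{T_0}^T\big(1+\log\tfrac T\tau\big)\tau^{-\frac{d+1}2+\delta_j}d\tau\lesssim\epsilon_2T^{\delta_j}.$$
Now let $|I|\le j$. We apply (4.4) to the first equation of (5.1), and the energy inequality to the second. This gives $\|Z^IU\|\lesssim\epsilon+\int_{T_0}^T\|Z^IF\|d\tau$. For $d\ge2$ we conclude by (9.1). ∎

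## §10 Energy inequalities for $d=1$

Here $N=8$, $k$ is dual to $Y$, and $\eta=k/T$. We index the three components by a *type* $\mathsf a\in\{0,1,2\}$. Put
$$\mu_0=\nu_0=|\eta|,\qquad\mu_1=\nu_1=\sqrt{3+\eta^2},\qquad\mu_2=\mu,\qquad\nu_2=\nu,$$
$$z_0=T^{1/2}(\dot\sigma+i|\eta|\sigma),\qquad z_1=\dot A+i\nu_1A,\qquad z_2=\dot G+i\nu G.$$
The components of $U$ are combinations of admissible multipliers applied to $z^\pm$. By (5.1),
$$\dot z_0=i\nu_0z_0-\frac{z_0}{2T}+F_0,\qquad\dot z_2=i\nu z_2+i\dot\nu G-\frac G{4T^2}+F_2,\tag{10.1}$$
and $z_1$ satisfies the analogue of the second equation. Note that $\dot\nu_{\mathsf a}\le0$.

### §10.1 The weight

For $\eta_*\in\{\frac14,\frac{\sqrt3}2,1\}$ let $\phi_*(\eta)=(\eta^2-\eta_*^2)/(\eta^2+1)$. Summing over these three values, define
$$\omega=\sum(\phi_*^2+T^{-1})^{-1/2},\qquad\log m=\delta^2\sum\Big[\operatorname{arsinh}\big(T^{1/2}\phi_*(\eta)\big)-\operatorname{arsinh}\big(T^{1/2}\phi_*(0)\big)\Big].$$
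At fixed $k$,
$$T\partial_T\operatorname{arsinh}(T^{1/2}\phi_*)=(\tfrac12\phi_*-\eta\phi_*')(\phi_*^2+T^{-1})^{-1/2}.$$
Moreover $\eta\phi_*'\ge0$, with strict inequality at $\pm\eta_*$. For small $\delta$ it follows that
$$\begin{gathered}
1\lesssim\omega\lesssim T^{1/2},\qquad1\le m\lesssim T^\delta,\qquad\omega+m\lesssim1\ \text{ for }|\eta|\le\tfrac18,\\
T\dot m/m\le\tfrac\delta2-\omega/C,\qquad|\dot m|+|\partial_km|\lesssim m\omega/T,\qquad|\partial_k\omega|\lesssim\omega^2/T.
\end{gathered}\tag{10.2}$$
We set
$$X^j=m\,\partial_Y^jz,\qquad\tilde{\mathcal E}_j(T)^2=\|X^j(T)\|^2+\int_{T_0}^T\|\omega^{1/2}X^j\|^2\frac{d\tau}\tau.\tag{10.3}$$

For a vector or operator valued function of $Y$ let $\|\mathcal O\|_\sharp=\|\mathcal O\|_{L^\infty_Y}+T^{-1/20}\|\mathcal O\|_{W^{3,1}_Y}$.

**Lemma 10.1.** *For Lipschitz $\gamma(\eta)$,*
$$\|[\gamma,\mathcal O]h\|\lesssim T^{-\frac9{10}}\|\mathcal O\|_\sharp\|h\|,\qquad\|\omega^{\frac12}\mathcal Oh\|+T^{\frac58}\|[m,\mathcal O]h\|\lesssim\|\mathcal O\|_\sharp\|\omega^{\frac12}h\|.$$

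PROOF. We have $\|\hat{\mathcal O}(k)\|\lesssim\langle k\rangle^{-3}T^{1/20}\|\mathcal O\|_\sharp$. The Lipschitz constants in $k$ of $\gamma$ and $\omega^{1/2}$ are $\lesssim T^{-1}$ and $\lesssim T^{-1/4}$. Between $k$ and $k'$ we have $\omega\lesssim\min(T^{1/2},\langle k-k'\rangle\omega(k'))$. Therefore
$$|m(k)-m(k')|\lesssim T^{-\frac34+\delta}\langle k-k'\rangle^{3/2}\omega(k')^{1/2}.$$
Young's inequality in $k$ concludes. ∎

### §10.2 The structure of the nonlinearity

Fix a dyadic interval $I$. Factors of type $0$ or $1$ are scalar, and those of type $2$ take values in $L^2_x$. On type $1$, $B$ means $\sqrt3$.

A *low factor* of type $\mathsf a\in\{1,2\}$, sign $\iota$ and size $\lambda_f$ is a function $f$ such that, with $r_f=\dot f-i\iota Bf$,
$$\|f\|_\sharp+T^{1/2}\|r_f\|_\infty+\|\partial_Yr_f\|_\infty\lesssim\lambda_f,\qquad\big\|\sup_Y[f]_B\big\|_{L^2(I)}\lesssim\lambda_f\ \text{ if }\mathsf a=2.$$
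A *high factor* of type $\mathsf b$, sign $\iota'$ and size $\lambda_h$ is a function $h$ such that, with $r_h=\dot h-i\iota'\nu_{\mathsf b}h$,
$$\|h\|+T^{1/2}\|r_h\|\lesssim\lambda_h,\qquad\big\|[h]_\nu\big\|_{L^2(I\times\mathbb R)}\lesssim\lambda_h\ \text{ if }\mathsf b=2.$$
It is *slow* if also $\|\eta h\|\lesssim T^{-1/2}\lambda_h$. In that case $\|\omega^{1/2}h\|\lesssim\lambda_h$, by (10.2). Admissible multipliers preserve high factors. Those depending only on $\xi$ preserve low factors.

A *local map* $\Lambda$ with output of type $\mathsf c$ is defined by
$$\langle\Lambda(f,h),g\rangle=\int\theta(x,\sigma)\,\tilde f\,\tilde h\,\overline{c(\xi)g}\,dx.$$
Here $\theta$ is Schwartz in $x$ and smooth in $\sigma$. The tilde is $B^{-1}$ on type $2$ and the identity on scalars, and $c=1$ if $\mathsf c\le1$. This form is bounded by $\|f\|_x\|h\|_x\|g\|_x$. Since $H^1_x$ is an algebra, *any one* of these three norms may be replaced by
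$$\|\cdot\|_-=\|\langle x\rangle^{-4}B^{-1}\cdot\|_x .$$

**Lemma 10.2.** *Let $j\le8$, $X=X^j$ and $\lambda=\epsilon_1T^{\delta_j}$. The components of $X$ are high factors of sign $+$ and size $\lambda$. Moreover*
$$m\,\partial_Y^jF=T^{-1/2}\sum\Lambda(f,h)+T^{-1/2}\sum c_0\big[p\,(B^{-1}f)(\nu^{-1}h)\big]+\mathcal R',\tag{10.4}$$
$$\|\mathcal R'\|\lesssim\epsilon_1T^{-1}\big(\lambda+T^{-1/8}\|\omega^{1/2}X\|\big).\tag{10.5}$$
*The sums are finite, and in the second all types are $2$. In each term $f$ is low, $h$ is high, and $\lambda_f\lambda_h\lesssim\epsilon_1\lambda$. The factor $h$ is slow, except in the* principal terms. *These occur for $j=8$, when all derivatives fall on one factor $V$ or $S_0$ of $\mathcal N_2$.*

PROOF. *Step 1: low factors.* Let $\delta'_0=0$ and $\delta'_i=(\delta_i+\delta_{i+1})/2=(i^2+i+\frac12)\delta$ for $i\ge1$. For $i\ge1$ and $l\ge0$ one checks
$$\delta'_i+\delta'_l\le\delta'_{i+l},\qquad\delta_i+\delta'_l\le\delta_{i+l}.\tag{10.6}$$
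We claim that for $i\le4$, $\partial_Y^i\alpha^\pm$ and $\partial_Y^i\zeta^\pm$ are low factors of size $\epsilon_1T^{\delta_i'}$.

The sup bound follows from (5.4) and $\|f\|_\infty^2\le2\|f\|\|f_Y\|$. The $W^{3,1}$ bound follows from (5.4) and $|Y|\le\log T$. The bounds on $r_f$ follow from (5.1)–(5.5) and (10.6). For $[\partial_Y^i\zeta]_B$ we use (7.1) and (7.6). The bilinear term and $\zeta_1$ contribute $\lesssim\epsilon_1^2T^{-1/2+\delta_i'}$ at each point, by (6.4), (2.4) and (10.6). The term $\zeta_2$ is covered by (7.7). By (5.5), the claim persists after multiplication by factors $\partial_Y^l\sigma$ with $l\le4$.

*Step 2: the expansion.* Expand $\partial_Y^jF$ by the Leibniz and chain rules. In each term select a factor $\psi$ with the largest number $i$ of derivatives. If $j=0$ select a component of $U$. The other factors carry at most $4$ derivatives, and together they form an operator $\mathcal O$. By (10.2), (5.5) and (5.6), $\|m\psi\|\lesssim\epsilon_1T^{\delta_i}$. Write
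$$m\mathcal O\psi=\mathcal Om\psi+[m,\mathcal O]\psi.$$
By Lemma 10.1 and (10.6), the commutator satisfies (10.5).

The term $\mathcal Om\psi$ also satisfies (10.5) if it comes from $\mathcal R$, or if $\mathcal O$ contains a factor $S$. Indeed $S$ and $T^{-1}V_Y$, with up to four derivatives, are $\lesssim\epsilon_1T^{-1/2}$ pointwise.

The remaining terms come from $\mathcal N_2$ and have the form shown in (10.4), where the second sum comes from $\mathcal Q$. Either $h=c\,(X^i_{\mathsf b})^\pm$, or $\psi=\partial_Y^i\sigma$ and $h=(m\partial_Y^i\sigma)f'$ with $f'$ low. The sizes are as stated, by (10.6).

*Step 3: high factors.* Let $\rho=m\partial_Y^i\sigma$. Then $\|\rho\|+T^{1/2}\|\partial\rho\|\lesssim\epsilon_1T^{\delta_i}$. Since $|\nu_{\mathsf b}-B|\le|\eta|$, the product $\rho f'$ is a slow high factor.

From (10.1), (10.2) and (10.4) we get $\|r_X\|\lesssim T^{-1/2}\lambda$. For the smoothing bound, apply Lemma 2.2 at each $k$, with $\gamma=\dot m/m$, to
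$$X_2-T^{-1/2}\sum c_0\mathcal B(f,h).$$
By (6.2), the sources with a Schwartz factor have weighted norm $\lesssim T^{-1/2}\lambda$. The others have norm $\lesssim\lambda$ in $L^1(I;L^2)$, by (6.3), (10.5) and (5.5). The subtracted term has norm $\lesssim T^{-1/2}\lambda$. So $X_2$ is a high factor. Finally $X^i$ is slow for $i<8$, because $\|\eta X^i\|=T^{-1}\|X^{i+1}\|$. ∎

### §10.3 The resonances

Put $(M_0,M_1,M_2)=(7M,1,1)$. The number $7$ is chosen for case (ii) below.

**Lemma 10.3.** *With $X,\lambda$ as in Lemma 10.2,*
$$\Big|\int_I\sum_{\mathsf c}M_{\mathsf c}\operatorname{Re}\,(m\partial_Y^jF_{\mathsf c}\,|\,X_{\mathsf c})\,dT\Big|\lesssim\epsilon_1\lambda^2.$$

PROOF. We call a term *acceptable* if it satisfies this bound. The term $\mathcal R'$ is acceptable by (5.5).

In the second sum of (10.4) we substitute (6.2), and move $\partial_T-i\nu$ onto $T^{-1/2}X_2$. By (6.3), all terms with $\mathcal B$ or Err are acceptable. By (6.1),
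$$\|p_x\Pi_x\|\lesssim\sup_Y[f]_B\,\|h\|+\|f\|_\infty\big\|[h]_\nu\big\|,$$
so this term is acceptable by Cauchy–Schwarz in $T$. The term $p_{xx}\Pi$ is a superposition of local maps. Hence only local maps remain.

*The phase.* Let $f$, $h$ and the output have types $\mathsf a,\mathsf b,\mathsf c$. Put $\mathcal O=\Lambda(f,\cdot)$ and
$$\Phi(\eta)=\iota\mu_{\mathsf a}(0)+\iota'\mu_{\mathsf b}(\eta)-\mu_{\mathsf c}(\eta).$$
Let $\rho_f=\dot f-i\iota\mu_{\mathsf a}(0)f$, $\rho_h=\dot h-i\iota'\mu_{\mathsf b}h$ and $\rho_X=\dot X_{\mathsf c}-i\mu_{\mathsf c}X_{\mathsf c}$. As $\nu-\mu=\xi^2/(\nu+\mu)$, we have $\|(\nu-\mu)h\|_-\lesssim[h]_\nu$. Therefore
$$\big\|\sup_Y\|\rho_f\|_-\big\|_{L^2(I)}\lesssim\lambda_f,\qquad\big\|\|\rho_h\|_-\big\|_{L^2(I\times\mathbb R)}\lesssim\lambda_h,\tag{10.7}$$
and likewise for $\rho_X$. In other words, near the kink the radiation behaves as a single mode of mass $2$.

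Put $\mathcal O_1=\Lambda(\rho_f,\cdot)+\dot\sigma\,\partial_\sigma\Lambda(f,\cdot)$. For a real multiplier $\gamma(T,k)$,
$$\begin{aligned}\frac d{dT}(\mathcal Oh|\gamma X_{\mathsf c})={}&i(\mathcal Oh|\gamma\Phi X_{\mathsf c})+\big(\mathcal O_1h+\mathcal O\rho_h+i\iota'[\mathcal O,\mu_{\mathsf b}]h\,\big|\,\gamma X_{\mathsf c}\big)\\&+(\mathcal Oh|\gamma\rho_X+\dot\gamma X_{\mathsf c}).\end{aligned}\tag{10.8}$$
Multiply by $T^{-1/2}$ and integrate. By (10.7) and Lemma 10.1,
$$\int_IT^{-1/2}(\mathcal Oh|\gamma\Phi X_{\mathsf c})\,dT\ \text{ is acceptable if }\ |\gamma|+T|\dot\gamma|\lesssim1.\tag{10.9}$$

At infinity $\Phi$ stays away from $0$. So by (10.9) we may insert on $X_{\mathsf c}$ a smooth even cutoff $\chi(\eta)$ near the zeros of $\Phi$. By Lemma 10.1 this cutoff can be moved between $X_{\mathsf c}$ and $h$.

The zeros solve $\mu_{\mathsf a}(0)=|\mu_{\mathsf b}\pm\mu_{\mathsf c}|$, with $\mu_{\mathsf a}(0)\in\{\sqrt3,2\}$. The complete list is as follows. The zeros with $\eta\neq0$ are simple.

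| case | $\mathsf a$ | $\{\mathsf b,\mathsf c\}$ | $\lvert\eta\rvert$ |
|---|---|---|---|
| (i) | $1$ or $2$ | $\{0,\mathsf a\}$ | $0$ |
| (ii) | $1$ | $\{0,2\}$ | $1/(2\sqrt3)$ |
| (iii) | $1$ | $\{0,0\}$ | $\sqrt3/2$ |
| (iii) | $2$ | $\{0,0\}$ | $1$ |
| (iii) | $2$ | $\{0,1\}$ | $1/4$ |

*Case (i).* By (5.2), the two arguments of type $\mathsf a$ are paired through
$$\langle H_\sigma H'_\sigma Eq,Eq'\rangle\quad\text{or}\quad\langle E'q,Eq'\rangle,$$
or through $\sigma$-derivatives of these forms. For $\mathsf a=1$ both forms vanish by parity. For $\mathsf a=2$ they vanish on constants, for every $\sigma$, because $W1$ is even. On the support of $\chi$ the norms $[\cdot]_B$ and $[\cdot]_\nu$ are equivalent. So Lemma 2.3 and Cauchy–Schwarz in $T$ show that these terms are acceptable.

In cases (ii) and (iii), $\chi$ vanishes near $0$. If $h$ is slow, then $\|\chi h\|\lesssim T^{-1/2}\lambda_h$ and the term is acceptable. Only the principal terms are left.

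*Case (ii).* Let $\theta=W^*\varphi'$. Differentiating $L\varphi=3\varphi$ gives $(L-3)\varphi'=-12HH'\varphi$. Hence $12W^*(HH'\varphi)=-(1+\xi^2)\theta$. By (5.2), the relevant terms of $MF_0$ and $F_2$ are
$$-T^{-1/2}A\,\langle(1+\xi^2)\theta_\sigma,G\rangle\qquad\text{and}\qquad2T^{-1/2}\dot A\,S_0\,\theta_\sigma.$$
In the principal terms $G$ becomes $\nu^{-1}\operatorname{Im}X_2$ and $S_0$ becomes $\operatorname{Re}X_0$. Also $A=\operatorname{Im}\alpha/\sqrt3$ and $\dot A=\operatorname{Re}\alpha$. The resonant monomials are $\alpha X_0\bar X_2$ and its conjugate. With the weights $M_{\mathsf c}$, their total contribution is
$$\frac12\operatorname{Re}\int_IT^{-1/2}\Big(\alpha X_0\theta_\sigma\,\Big|\,\Big[1-\frac{7(1+\xi^2)}{2\sqrt3\,\nu}\Big]\chi X_2\Big)dT.$$
At $\xi=0$ and $|\eta|=1/(2\sqrt3)$ we have $\nu=7/(2\sqrt3)$, so the bracket vanishes there. On the support of $\chi$ it therefore equals $\gamma(\eta)\Phi+c\,\xi$ with $\gamma$ smooth. The first part is acceptable by (10.9). The second is acceptable by the bound on $[X_2]_\nu$, since $\theta$ is Schwartz.

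*Case (iii).* Now $\mathsf b,\mathsf c\le1$, and $\mathcal O$ is a scalar function. It is a multiple of $\alpha$, or it is $\langle\zeta,\theta\rangle$ with $\theta$ Schwartz in $x$ and smooth in $\sigma$. We claim
$$\|\mathcal O\|_\sharp+T^{1/2}\|\mathcal O_1\|_\sharp\lesssim\epsilon_1.\tag{10.10}$$
The only term not covered by (5.1)–(5.5) is $\langle(B-2)\zeta,\theta\rangle$. We split $\zeta$ by (7.1) and (7.6). The bilinear term and $\zeta_1$ are estimated as in Step 1 of Lemma 10.2. For $\zeta_2$ we use the second bound in (7.7), as $B-2$ is divisible by $\xi$.

Next, (10.1), (10.2), Lemma 10.1 and Lemma 10.2 give
$$T^{1/2}\big(\|\omega^{1/2}\rho_h\|+\|\omega^{1/2}\rho_X\|\big)\lesssim\lambda+\|\omega^{1/2}X\|.\tag{10.11}$$
In (10.8) take $\gamma=\chi\Phi/(\Phi^2+T^{-1})$. The zeros of $\Phi$ are simple and lie among the $\pm\eta_*$. Hence
$$|\gamma|+T^{1/2}|\dot\gamma|+T^{1/2}|\chi-\gamma\Phi|\lesssim\omega.$$
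The boundary terms are acceptable because $T^{-1/2}\omega\lesssim1$. In each other term we put one factor $\omega^{1/2}$ on each side of the product. By Lemma 10.1, (10.10), (10.11) and (5.5),
$$\Big|\int_IT^{-1/2}(\mathcal Oh|\chi X_{\mathsf c})\,dT\Big|\lesssim\epsilon_1\lambda^2+\epsilon_1\int_I\big(\lambda^2+\|\omega^{1/2}X\|^2\big)\frac{dT}T\lesssim\epsilon_1\lambda^2.\qquad∎$$

**Lemma 10.4.** *For $d=1$ we have $\mathcal E_j+\tilde{\mathcal E}_j\lesssim\epsilon_2T^{\delta_j}$.*

PROOF. Let $\mathcal D=\sum M_{\mathsf c}\|X_{\mathsf c}\|^2$. In (10.1), the terms $-z_0/2T$ and $i\dot\nu G$ contribute nonpositive amounts to $\dot{\mathcal D}$, and so does $i\dot\nu_1A$. We use (10.2) and sum Lemma 10.3 over dyadic intervals:
$$\mathcal D(T)+\frac1C\int_{T_0}^T\|\omega^{1/2}X\|^2\frac{d\tau}\tau\le C\epsilon^2+C\epsilon_1^3T^{2\delta_j}+\int_{T_0}^T\Big(\frac\delta\tau+\frac C{\tau^2}\Big)\mathcal D\,d\tau.$$
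Since $2\delta_j>\delta$, Gronwall's inequality bounds $\tilde{\mathcal E}_j$. The bound on $\mathcal E_j$ follows from $m\ge1$ and Lemma 9.1. ∎

## §11 Closing the estimates

We return to general $d$.

**Lemma 11.1.** *$\|\dot V\|_x+\|BV\|_x\lesssim\epsilon_2e^{-dR/2}$.*

PROOF. Fix $Y$ and let
$$\mathcal F=\tfrac12\|\dot V\|_x^2+\tfrac12\|BV\|_x^2+\int\big(2T^{-d/2}H_\sigma(EV)^3+\tfrac12T^{-d}(EV)^4\big)dx.$$
By (5.4), $\mathcal F$ is comparable to its quadratic part. We differentiate it using (3.1) and (5.1).

- The pure powers cancel, up to $CT^{-3/2}\mathcal F$.
- The term $\dot\sigma\langle\mathcal K\dot V,\dot V\rangle$ vanishes, and $T^{-1}\dot\sigma\mathcal KV$ contributes at most $CT^{-2}\mathcal F$.
- The term $(\square\sigma)\mathcal KV$ contributes at most $CT^{-1-\kappa}\mathcal F$, by (7.4).
- The terms $T^{-2}(\Delta+\frac{d(d-2)}4)V$, $T^{-2}\nabla\sigma\cdot\nabla V$ and $T^{-d/2}SS$ have norm $\lesssim\epsilon_2T^{-3/2}e^{-(d-1)R/2}$. This follows from (4.2), Lemmas 9.1 and 10.4, and (5.5) when $d=1$.

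Thus
$$|\dot{\mathcal F}|\lesssim T^{-1-\kappa}\mathcal F+\epsilon_2T^{-3/2}e^{-(d-1)R/2}\mathcal F^{1/2}.$$
We integrate from $\max(T_0,e^R)$. If $e^R>T_0$, then $\mathcal F$ vanishes at that time, by (4.1). Otherwise $R$ is bounded and $\mathcal F(T_0)\lesssim\epsilon^2$. ∎

Lemmas 8.1, 9.1, 10.4 and 11.1 prove Proposition 5.1.

PROOF of Theorem 1.1. Take $\epsilon_1=C_0\epsilon$ with $C_0$ large, and then take $\epsilon_0$ small. Then (5.4)–(5.5) hold near $T_0$, and Proposition 5.1 improves them by a factor $1/2$. They bound $w$ in $L^\infty$. In the variables $(T,x,Y)$, $w$ is a compactly supported solution of a semilinear wave equation, so it extends smoothly beyond any finite $T^*$. Hence $T^*=\infty$.

Lemma 8.1 and $T\approx\varrho$ give the bound on $\sigma$. Lemma 11.1 and (4.1) give $\|v\|_{H^1_x}\lesssim\epsilon(Te^R)^{-d/2}\le\epsilon t^{-d/2}$. The region $T\le T_0$ was treated in §4. ∎

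## §12 Asymptotics in 2D

Let $d=1$.

PROOF of Theorem 1.2(b). In Duhamel's formula for (8.1), extend the integral to $\tau=\infty$. By Lemma 4.1 and (8.2), this defines a free wave $\sigma^\infty$ with $\|\sigma-\sigma^\infty\|_\infty\lesssim\epsilon^2T^{-\kappa}$. Its two d'Alembert profiles have bounded variation. So we can write
$$\sigma^\infty=h_+(t-y)+h_-(t+y)-\sigma_\infty,\qquad h_\pm(+\infty)=\sigma_\infty.$$
Since $\sigma=0$ for $0<t-|y|\le1$, we get $h_\pm=0$ on $]0,1]$ and $|h_\pm(r)-\sigma_\infty|\lesssim\epsilon r^{-\kappa/2}$. We extend $h_\pm$ by $0$, use $t\le T^2$, and undo the time translation. This gives the estimate.

Up to $O(\epsilon^2)$, $\sigma^\infty$ is the free wave with Cauchy data $-M^{-1}\langle w_j,H'\rangle$. So d'Alembert's formula gives the value of $\sigma_\infty$. ∎

Now fix $Y$ and let $e=\frac12|\alpha|^2$. In the next lemma the symbol $O$ denotes a pointwise bound. We write $f\equiv g$ if $|\int_T^{T'}(f-g)|\lesssim\epsilon^2T^{-\kappa}$ for all $T'\ge T$, uniformly in $Y$.

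**Lemma 12.1.** *$\dot e\equiv-\Gamma e^2/T$.*

PROOF. By (3.1) and Lemma 7.1, for some constants $b_1,b_2$,
$$\ddot A+3A=b_1T^{-\frac12}A^2+b_2T^{-1}A^3+2T^{-\frac12}A\langle\beta_\sigma,G\rangle-6T^{-\frac12}\langle H_\sigma\varphi_\sigma,(W_\sigma G)^2\rangle+O(\epsilon T^{-1-\kappa}).$$
Multiply by $\dot A$. The first two terms become $\equiv0$ after an integration by parts. The fourth has frequencies $\pm\sqrt3\pm2\pm2\ne0$, and we integrate by parts as in (10.8). Each resulting term keeps a factor $cB^{-1}\zeta^\pm$, which gains $T^{-\kappa}$. By (10.7) it is also $\equiv0$. With $\rho=2A\dot A=\operatorname{Im}(\alpha^2)/\sqrt3$ we get
$$\dot e\equiv T^{-1/2}\rho\,\langle\beta_\sigma,G\rangle.$$

Let $\tilde\rho=2\dot A^2-6A^2$. By the equations and Lemma 7.1,
$$\frac d{dT}\big(\rho\langle\beta_\sigma,\dot G\rangle-\tilde\rho\langle\beta_\sigma,G\rangle\big)=\rho\langle8\beta_\sigma+\beta''_\sigma,G\rangle+T^{-\frac12}\rho A^2\|\beta\|_x^2+O(\epsilon^2T^{-\frac12-\kappa}).$$
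Since $\rho A^2=\frac12\partial_T(A^4)$, it follows that $\dot e\equiv-\frac18T^{-1/2}\rho\,\langle\beta''_\sigma,G\rangle$.

Let $\hat\beta$ be the unitary Fourier transform, and put
$$\Xi(t)=-\int\xi^2\,\frac{\sin tB}B\,|\hat\beta|^2d\xi .$$
By (2.4), $|\Xi(t)|\lesssim\langle t\rangle^{-3/2}$. We insert $G=B^{-1}\operatorname{Im}\zeta$ and use (7.1), (7.6), (7.7) and Lemma 7.1. Replacing $\sigma(\tau)$ by $\sigma(T)$ as in §8, we find
$$\langle\beta_\sigma'',G\rangle=\int_{T_0}^T\Xi(T-\tau)\tau^{-1/2}A^2(\tau)\,d\tau+O(\epsilon T^{-\frac12-\kappa}).$$
The range $T-\tau\ge T^{1/2}$ contributes $O(\epsilon^2T^{-3/4})$. For $t=T-\tau\le T^{1/2}$ we have $\alpha(\tau)=e^{-i\sqrt3t}\alpha(T)+O(\epsilon tT^{-1/2})$. So by (7.5), with the same error as before,
$$\langle\beta_\sigma'',G\rangle=\tfrac16T^{-1/2}\int_0^\infty\Xi(t)\Big(|\alpha|^2-\operatorname{Re}\big(\alpha^2e^{-2i\sqrt3t}\big)\Big)dt.$$

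Quartic monomials in $\alpha,\bar\alpha$ other than $|\alpha|^4$ oscillate, and they are $\equiv0$ after division by $T$. Also
$$\int_0^\infty\Xi(t)\sin(2\sqrt3t)\,dt=-\pi\sqrt8\,|\hat\beta(\sqrt8)|^2.$$
Therefore $\dot e\equiv-\frac\pi{6\sqrt6}|\hat\beta(\sqrt8)|^2e^2/T$.

It remains to compute the constant. By (2.1),
$$\beta=9(1+\partial_x)^{-1}(2+\partial_x)^{-1}\partial_x\big(\tfrac52\operatorname{sech}^6-\tfrac94\operatorname{sech}^4\big).$$
The transform of $\operatorname{sech}^2$ is $\sqrt{\pi/2}\,\xi/\sinh(\pi\xi/2)$. Passing from $\operatorname{sech}^j$ to $\operatorname{sech}^{j+2}$ multiplies the transform by $(\xi^2+j^2)/(j(j+1))$. Hence $|\hat\beta(\sqrt8)|^2=54\pi/\sinh^2(\pi\sqrt2)$, which gives $\Gamma$. ∎

PROOF of Theorem 1.2(a) and (c). By Lemma 12.1 there is a function $\tilde e$ with
$$\dot{\tilde e}=-\Gamma e^2/T,\qquad|\tilde e-e|\le C_1\epsilon^2T^{-\kappa}.$$
Let $T_1\le\infty$ be the first time at which $\tilde e\ge2C_1\epsilon^2T^{-\kappa}$. Before $T_1$ we have $e\lesssim\epsilon^2T^{-\kappa}$. While this inequality for $\tilde e$ holds, we have $\tilde e/2\le e\le2\tilde e$ and $T\dot{\tilde e}/\tilde e\ge-C\epsilon^2>-\kappa/2$. So it persists after $T_1$, and
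$$1/\tilde e(T)\ge1/\tilde e(T_1)+\tfrac\Gamma4\log(T/T_1)\gtrsim\epsilon^{-2}T_1^\kappa+\log(T/T_1)\gtrsim\epsilon^{-2}+\log T.$$
By Lemma 7.1, $|v|\lesssim T^{-1/2}(e^{1/2}+\epsilon T^{-\kappa})$. This proves (a).

If $T_1<\infty$, then $T^{\kappa/2}\tilde e$ increases after $T_1$. Hence $e/\tilde e\to1$, and so $e\log T\to1/\Gamma$.

Now take $Y=0$ and data as in (c). The linearized amplitude solves $a_{tt}-a_{yy}+3a=0$. By stationary phase, its quantity $\epsilon^{-2}t(a_t^2+3a^2)(t,0)$ has a positive limit. We choose first a large time and then a small $\epsilon$, and find $T_1<\infty$. This gives the limit in (c).

Finally $\ddot A=-3A+O(T^{-1/2})$. If $A$ were $o((\log T)^{-1/2})$, the same would hold for $\dot A$ by interpolation. That contradicts the limit just proved. Since $|a|\lesssim\|v\|_{L^\infty_x}$, the last assertion follows. ∎

REMARK. For $d\ge2$ the first display in the proof of Lemma 12.1 reduces to $\ddot A+3A=b_1T^{-d/2}A^2+O(\epsilon T^{-1-\kappa})$. So $\dot e\equiv0$, and for data as in (c), $e$ has a positive limit at the vertex of $\mathbb H^d$. Also, by (4.5) and (8.2), $\sigma$ differs from the linearized solution by $O(\epsilon^2T^{1-d})$. A nonzero free wave with compactly supported data attains the rate $t^{-(d-1)/2}$ near the light cone. Together with Theorem 1.2, this shows that neither power of $t$ in (1.3) can be improved, for any $n\ge2$.

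## References

[A] S. Alinhac, *The null condition for quasilinear wave equations in two space dimensions I*, Invent. Math. 145 (2001).

[BJQU] J. J. Blanco-Pillado, D. Jiménez-Aguilar, J. M. Queiruga, J. Urrestilla, *The dynamics of domain wall strings*, arXiv:2209.12945.

[BM] J. Bedrossian, N. Masmoudi, *Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations*, Publ. Math. IHÉS 122 (2015).

[C] S. Cuccagna, *On asymptotic stability in 3D of kinks for the $\phi^4$ model*, Trans. Amer. Math. Soc. 360 (2008), 2581–2614.

[CDKP] G. Chen, G. Y. Diebou, A. Kairzhan, F. Pusateri, *Global dynamics for the 1d quartic Klein–Gordon equation with an internal mode*, arXiv:2610.06456.

[CLY] G. Chen, Y. Li, Z. Yang, *Asymptotic stability of moving kinks with an internal mode*, arXiv:2611.13279.

[DFX] J.-M. Delort, D. Fang, R. Xue, *Global existence of small solutions for quadratic quasilinear Klein–Gordon systems in two space dimensions*, J. Funct. Anal. 211 (2004).

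[DM] J.-M. Delort, N. Masmoudi, *Long-time dispersive estimates for perturbations of a kink solution of one-dimensional cubic wave equations*, Mem. Eur. Math. Soc. 1 (2022).

[Ho] L. Hörmander, *Lectures on nonlinear hyperbolic differential equations*, Springer, 1997.

[HPW] D. Henry, J. Perez, W. Wreszinski, *Stability theory for solitary-wave solutions of scalar field equations*, Comm. Math. Phys. 85 (1982).

[K] S. Klainerman, *Global existence of small amplitude solutions to nonlinear Klein–Gordon equations in four space-time dimensions*, Comm. Pure Appl. Math. 38 (1985).

[KM] M. Kowalczyk, Y. Martel, *Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode*, arXiv:2203.04143.

[KMM] M. Kowalczyk, Y. Martel, C. Muñoz, *Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space*, J. Amer. Math. Soc. 30 (2017), 769–798.

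[LS] J. Lührmann, W. Schlag, *Asymptotic stability of the sine-Gordon kink under odd perturbations*, Duke Math. J. 172 (2023).

[MM] N. Manton, H. Merabet, *$\phi^4$ kinks: gradient flow and dynamics*, Nonlinearity 10 (1997).

[Sh] J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).

[SW] A. Soffer, M. I. Weinstein, *Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations*, Invent. Math. 136 (1999).

[VV] Vachaspati, T. Vachaspati, *Travelling waves on domain walls and cosmic strings*, Phys. Lett. B 238 (1990).
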